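\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxed,section]{algorithm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\emd}{EMD}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Linear Programs, Noisy Channels, and Near Neighbor Search for Earth Mover Distance}
\author{Claude}
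\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give data structures for approximate near neighbor search under the
{\em Earth-Mover Distance (EMD)}. For $n$ data points and any constant
$\rho>0$, they use space $n^{1+\rho}$ and query time $n^\rho$, up to
factors polynomial in the size of one point. The approximation factor
is $O(\log\log\log\Delta)$ for $\Delta\times\Delta$ images, and
$O(\log\log s)$ for weighted sets of $s$ vectors in any dimension. The
previous factors were $O(\log\Delta)$ and $\tilde O(\log s)$.

Both results rest on a general theorem: every norm that is the value
of a linear program of size $M$ admits near neighbor search with
approximation $O(\log\log M)$. We prove it by turning smoothed primal
and dual solutions into {\em noisy channels}.
\end{abstract}

\section{Introduction}

A basic way to use a large collection of images or documents is to look
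up an item that resembles a given one. The task is formalized as the
{\em approximate near neighbor} problem. We are given a set $P$ of $n$
points in a metric space, a radius $r$ and an approximation factor $C$.
We must preprocess $P$ so that, for any query $q$ within distance $r$
of $P$, we can find with probability $2/3$ a point $y^*\in P$ such that
\begin{equation}\label{e:ann}
\dist(q,y^*)\le Cr .
\end{equation}
Approximate {\em nearest} neighbor search reduces to this
problem~\cite{HIM12}. We say that a scheme has {\em exponent} $\rho$
and {\em overhead} $T$ if its expected query time is $n^\rho T$, and
its expected space and preprocessing time are $n^{1+\rho}T$. The aim is
an arbitrarily small constant exponent, with overhead polynomial in the
size of one point. This can be achieved with $C=O(1)$ for $\ell_1$ and
$\ell_2$~\cite{HIM12}, and with $C=O(\log\log d)$ for
$\ell_\infty^d$~\cite{Ind01}.

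For images and sets of features, however, a better measure of
similarity is often the {\em Earth-Mover Distance}~\cite{RTG00}: the
least cost of transporting one distribution of mass onto another. The
standard way to search under EMD over the grid $[\Delta]^2$ is to embed
it into $\ell_1$ by the {\em pyramid transform}, which lists the
weighted masses of the cells of a quadtree~\cite{Cha02,IT03}. This
gives $C=O(\log\Delta)$. The schemes of~\cite{AIK09,ADIW09} reach
smaller factors, but use space exponential in a power of $\Delta$. For
sets of $s$ vectors in high dimension, the factor $O(\log^2 s)$
of~\cite{AIK08} was reduced to $\tilde O(\log s)$ by Jayaram,
Waingarten and Zhang~\cite{JWZ24}.

Both logarithms are inherent in the methods used. Embedding planar EMD
into $\ell_1$ requires distortion $\Omega(\log\Delta)$ (\cite{GO26},
improving on~\cite{NS07}). In high dimension, even data-dependent
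hashing loses $\Omega(\log s)$ if near points are to collide with
constant probability~\cite{JWZ24}. On the other hand, Indyk and
Price~\cite{IP11} showed that for {\em sparse recovery} under EMD the
distortion of the pyramid transform need not appear in the final
guarantee. In this paper we show that it can almost entirely be avoided
for search as well.

{\bf Results.} We give schemes with any constant exponent $\rho>0$ and
the parameters listed in Figure~\ref{f:results}. The most general one
applies to every norm whose value is computed by a linear program (LP)
of size $M$; see Definition~\ref{d:lp}. For EMD, the improvement is
exponential in high dimension and doubly exponential in the plane.

\begin{figure}[ht]
\begin{center}\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Distance & Overhead & Previous approx. & New approx. & Theorem\\
\hline
Norm with an LP of size $M$ & $\poly(M)$ &
 $2^{\tilde O(\sqrt{\log M})}$ \cite{ANN18b} & $\log\log M$ & \ref{t:lp}\\
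EMD over an $N$-point metric & $\poly(N)$ &
 $\log N$ \cite{Cha02,FRT04} & $\log\log N$ & \ref{t:lp}\\
EMD over $[\Delta]^2$ & $\poly(\Delta)$ &
 $\log\Delta$ \cite{Cha02,IT03} & $\log\log\log\Delta$ & \ref{t:planar}\\
EMD, $s$ points in $\ell_1^d$ or $\ell_2^d$ & $\poly(s,d)$ &
 $\tilde O(\log s)$ \cite{JWZ24} & $\log\log s$ & \ref{t:sparse}\\
\hline
\end{tabular}
\caption{Approximation factors, up to constants that depend on $\rho$.}
\label{f:results}
\end{center}
\end{figure}

The first row contains the bound of~\cite{Ind01} for $\ell_\infty$ (with
a larger query time), and that bound is optimal in restricted models of
computation~\cite{ACP08,KP12}. We prove no lower bound for EMD. Whether
a constant factor is possible there remains open.

\paragraph{Connections and applications}
Doubly logarithmic factors were previously obtained for product spaces
and for spaces that embed into them~\cite{Ind02,AIK09,ANN17}, with a
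loss at each level of nesting. Sums, maxima, subspaces and quotients of
norms with small LPs again have small LPs. Our bound therefore holds
for any depth of nesting. It also covers quotients of $\ell_1$, such as
EMD, which come with no product structure.

The last row applies to the $k$-sparse {\em signatures} of images, which
by~\cite{IP11} can be recovered from $O(k\log(\Delta^2/k))$ linear
measurements. If the data and the query are all within EMD $O(r)$ of
their signatures, then searching among the signatures solves the
original problem with approximation $O(\log\log k)$.

\paragraph{Techniques}
Let $y$ be a random data point. We look for a way of turning $y$ into a
random symbol that reveals some amount $I$ of information about $y$,
while any query near $y$ can predict the distribution of the symbol to
within relative entropy $\eps I$. Section~\ref{s:framework} shows that
such {\em channels} give a scheme with exponent $O(\eps)$. Only the
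ratio of the two quantities matters. In particular, both may be large,
so the barrier of~\cite{JWZ24} does not apply.

To construct a channel, we read a primal or dual solution of the LP for
$y$ as a distribution over the variables. This reveals $O(\log M)$ bits,
but it is unstable. We therefore trade the quality of the solution
against the information it reveals, at a price of $t$ per unit. The
solutions then become stable, with relative entropy $O(1/t)$ times the
distance. At price $t\approx1/\log M$ the total cost is negligible. At
price $t=1$, complementary slackness shows that it cannot be negligible
for both the primal and the dual. So one of the $O(\log\log M)$
doublings of $t$ raises the cost noticeably, and there
$tI=\Omega(1/\log\log M)$. This is the channel we need.

In the plane we begin by applying the pyramid transform to the optimal
{\em flow} of an image, rather than to the image. Either this already
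gives a channel, or the flows can be blurred until they reveal only
$O(\log\log\Delta)$ bits. In the latter case $O(\log\log\log\Delta)$
doublings suffice. In high dimension we use hashing to reduce to a
ground set of $\poly(s)$ points.

Several ingredients have earlier sources. The dichotomy between a dense
ball and a data-dependent way of splitting the points is
from~\cite{Ind01,ANN18a,KNT21}. Our framework is a form of
locality-sensitive filtering~\cite{BDGL16,ALRW17}, and is related to
entropy-based search~\cite{Pan06} and to message
compression~\cite{BR11}. Equation~\eqref{e:slack} is the slack
factorization of Yannakakis~\cite{Yan91}. Entropy has been used to
simplify such factorizations in lower bound proofs (e.g.,~\cite{LRS15})
and to regularize transportation problems~\cite{Cut13}. The blurring in
Section~\ref{s:planar} follows a Calder\'on--Zygmund decomposition. The
idea in Section~\ref{s:sparse} of treating separately the points that
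are well represented by a small sample is from~\cite{JWZ24}.

\section{Preliminaries}

\paragraph{Notation}
We write $B(y,R)$ for a closed ball, and
$\KL{p}{p'}=\sum_i p_i\ln(p_i/p'_i)$ for relative entropy. Pinsker's
inequality states that $\|p-p'\|_1^2\le2\KL{p}{p'}$. Suppose that $y$ is
random, and that each value of $y$ determines a distribution $w_y$ on a
finite alphabet. We set $\bar w=\E w_y$, and call
$I(w)=\E\KL{w_y}{\bar w}$ the {\em information} of $w$. For every
distribution $\sigma$,
\begin{equation}\label{e:info}
\E\KL{w_y}{\sigma}=I(w)+\KL{\bar w}{\sigma}.
\end{equation}
Taking $\sigma$ proportional to a vector $\omega$ shows that
\begin{equation}\label{e:dom}
I(w)\le\ln\|\omega\|_1\qquad\text{if $w_y\le\omega$ coordinatewise for all $y$.}
\end{equation}

\paragraph{LP norms}
\begin{definition}\label{d:lp}
A norm on a subspace $X\subseteq\R^d$ {\em has an LP of size $M$} if
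$d\le M$ and we are given $A\in\R^{d\times M}$ and $c\in\R^M$ such that
\[
\|x\|=\min\{\ip{c}{a} : Aa=x,\ a\ge0\}\qquad\text{for all }x\in X.
\]
\end{definition}
Homogeneous side constraints can be expressed by padding $x$ with
zeros. We always include a {\em dummy} variable, which has cost $1$ and
a zero column. Define
\[
\Ac=\{a\ge0:\ip{c}{a}=1,\ Aa\in X\},\qquad
\Bc=\{g: b(g)\ge0\},\qquad\text{where } b(g)=c-A^Tg .
\]
Then $A$ maps $\Ac$ onto the unit ball of $X$, and by LP duality
$\|x\|=\max_{g\in\Bc}\ip{g}{x}$. Both facts remain true if we intersect
$\Ac$ and $\Bc$ with a large enough cube, so we take these sets to be
polytopes. For all $a\in\Ac$ and $g\in\Bc$,
\begin{equation}\label{e:slack}
\ip{a}{b(g)}=1-\ip{g}{Aa}\in[0,2].
\end{equation}

\paragraph{EMD}
For finitely supported distributions $x,y$ on a {\em ground} metric
space, $\emd(x,y)$ is the minimum of $\sum_{u,v}\gamma(u,v)\dist(u,v)$
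over all couplings $\gamma$ of $x$ and $y$. Equivalently, it is the cost
of the cheapest flow with divergence $x-y$. If the ground space has $N$
points, this is a norm on the vectors with coordinate sum zero, and it
has an LP of size $O(N^2)$. Images are scaled to have total mass $1$,
and $[\Delta]^2$ carries the $\ell_1$ distance.

\paragraph{Assumptions}
The parameters $\rho,\eps\in(0,1)$ are constants, and iterated
logarithms are taken to be at least $1$. We count operations on real
numbers at unit cost. The input is rational, and $\poly(\cdot)$ includes
a polynomial in the bit length of an input number. The degrees of the
polynomials do not depend on $\rho$. We have not optimized constants,
and we fix $\eta=10^{-6}$ throughout.

\section{Framework for near neighbor search}\label{s:framework}

In this section we reduce near neighbor search in a metric space $X$ to
the construction of channels. Let $\mu$ be a distribution with finite
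support $Y\subseteq X$, and let $y\sim\mu$. An {\em $(\eps,m)$-channel
of radius $r$} for $\mu$ consists of distributions $w_y$ for $y\in Y$
and $\hat w_q$ for $q\in X$, on a common alphabet, with three
properties:
\begin{enumerate}[A.]
\item\label{p:nondeg} (Non-degeneracy.) $I(w)\ge1/m$, and all entries of
every $w_y$ and $\hat w_q$ are at least $1/m$.
\item\label{p:stable} (Stability.) If $\dist(y,q)\le r$, then
$\KL{w_y}{\hat w_q}\le\eps I(w)$.
\item\label{p:short} (Succinctness.) The map $q\mapsto\hat w_q$ can be
stored in $\poly(m)$ space and evaluated in $\poly(m)$ time.
\end{enumerate}
Property~\ref{p:nondeg} implies $I(w)\le\ln m$. The properties are
preserved when $m$ grows, so we assume that $m$ is an integer that is
large enough in terms of $\eps$.

\begin{theorem}\label{t:framework}
Suppose that points of $X$ can be stored, and their distances computed,
at cost $\poly(m)$. Suppose also that there is a procedure that, given
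any $\mu$ with finite support $Y$, runs in expected time $|Y|\poly(m)$
and returns either
\begin{enumerate}[(a)]
\item a {\em dense ball}, i.e., a point $y_0\in Y$ with $\mu(B(y_0,R))>1/2$, or
\item an $(\eps,m)$-channel of radius $r$ for $\mu$.
\end{enumerate}
Then there is a scheme for radius $r$ with approximation $1+R/r$,
exponent $O(\eps)$ and overhead $\poly(m)$.
\end{theorem}

\subsection{Filters}

Imagine that an unknown point of $Y$ sends us symbols, each through a
channel designed for our current posterior on that point.
Algorithm~\ref{a:filter} samples a transcript of this process, which we
call a {\em filter}.

\begin{algorithm}[ht]
\caption{Sampling a filter for a set $Y$}\label{a:filter}
Give every $y\in Y$ the score $L(y)=1$. Call $y$ {\em active} while
$L(y)<m$. Repeat:
\begin{enumerate}
\item Stop if the total score of the active points is less than
$|Y|/64$, or if the total information of the channels used so far is at
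least $128\ln m$.
\item Call the procedure of Theorem~\ref{t:framework} on the
distribution $\mu$ proportional to $L$ on the active points. If it
returns a ball, report the ball and stop.
\item Otherwise it returns a channel $(w,\hat w)$. Draw $z\sim\bar w$
and record $(\hat w,z,\bar w(z))$. Multiply the score of each active
$y$ by $w_y(z)/\bar w(z)$.
\end{enumerate}
\end{algorithm}

Unless stated otherwise, $L(y)$ denotes the final score. The score
$\hat L(q)$ of a query is the maximum, over all prefixes of the filter,
of the product of the ratios $\hat w_q(z)/\bar w(z)$. A filter has
$O(m\log m)$ steps by Property~\ref{p:nondeg}. Hence it takes $\poly(m)$
space, and $\hat L(q)$ can be computed in $\poly(m)$ time.

Let $\Pr_y$ be the law of the modified process in which $z$ is drawn
from $w_y$, instead of $\bar w$, as long as $y$ is active. At every step
the current score of $y$ is the likelihood ratio of the two processes.
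In particular $\Pr_y[\mathcal E]=\E[L(y)1_{\mathcal E}]$ for every event
$\mathcal E$. Define
\[
p_y={\Pr}_y[L(y)\ge m]\qquad\text{and}\qquad\Gamma=e\cdot m^{516\eps}.
\]

\begin{lemma}\label{l:filter}
Algorithm~\ref{a:filter} has the following properties.
\begin{enumerate}[(i)]
\item At all times $\sum_yL(y)=|Y|$ and $L(y)\le m^2$. A reported ball
contains at least $|Y|/(128m)$ points of $Y$.
\item For every $q\in X$ and $u>0$, we have $\Pr[\hat L(q)\ge u]\le1/u$.
\item If a ball is reported with probability at most $1/32$, then
$p_y\ge7/8$ for at least half of the points $y\in Y$.
\item If $\dist(y,q)\le r$, then $\Pr_y[\hat L(q)\ge L(y)/\Gamma]\ge3/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A step preserves the total score because $\bar w=\sum_y\mu(y)w_y$.
It multiplies scores less than $m$ by factors at most $m$. The active
points in a reported ball have total score at least $|Y|/128$, and each
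has score less than $m$.

(ii) The prefix products form a non-negative martingale that starts at
$1$, so this is the maximal inequality.

(iii) Choose $y\in Y$ uniformly and run the process under $\Pr_y$.
By~(i), the filter then has its original law, and the posterior of $y$
at any step is the current score divided by $|Y|$. Thus, given the
history and the event that $y$ is active, $y$ has law $\mu$. The
conditional expected increase of $\ln L(y)$ in the step is then exactly
$I(w)$. If $S$ is the total information of the channels used while $y$
is active, it follows that
\[
\E S=\E\ln L(y)\le2\ln m .
\]
There are three ways to stop with $y$ still active. First, the total
active score may be below $|Y|/64$; given this, $y$ is active with
probability at most $1/64$. Second, we may have $S\ge128\ln m$, which
has probability at most $1/64$. Third, a ball may be reported. So the
average of $1-p_y$ is at most $1/16$, and Markov's inequality finishes
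the proof.

(iv) Let $\Lambda$ be the product of $w_y(z)/\hat w_q(z)$ over the steps
in which $y$ is active. These steps form a prefix, so
$\hat L(q)\ge L(y)/\Lambda$. The channels of a filter have total
information at most $129\ln m$, so Property~\ref{p:stable} gives
$\E_y\ln\Lambda\le129\eps\ln m$. Also $\E_y[1/\Lambda]=1$, since each
factor has conditional mean $1$. The variable $\ln\Lambda+1/\Lambda-1$
is non-negative, so with probability at least $3/4$ it is at most
$516\eps\ln m$. In that case $\Lambda\le\Gamma$.
\end{proof}

\subsection{The data structure}

The data structure consists of independent trees, each built by applying
Algorithm~\ref{a:tree} to $P$.

\begin{algorithm}[ht]
\caption{Building and searching the node for a set $P'$}\label{a:tree}
{\bf Preprocessing.} Set $Y=P'$. While $|Y|>|P'|/m$:
\begin{enumerate}
\item Sample $m^5$ trial filters for $Y$. If one reports a ball, store
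its center, delete its points from $Y$, and go to the next iteration.
\item Estimate each $p_y$ by the average of $L(y)1_{L(y)\ge m}$ over the
trials. Let $G$ be the set of points with estimate at least $13/16$. If
$|G|<|Y|/4$, go to the next iteration.
\item For each $j=m,\ldots,2m^2$, sample and store a fresh filter for
$Y$, with scores $L_j$ and $\hat L_j$. Attach to it a child with the set
$\{y\in G: m\le L_j(y)\le j<2L_j(y)\}$. Then delete $G$ from $Y$.
\end{enumerate}
Put what is left of $Y$ in a {\em default} child. Recurse on all
non-empty children.

\medskip
{\bf Query.} If a stored center is within $R+r$ of $q$, return it.
Otherwise search the default child, and the child of each stored filter
with $\hat L_j(q)\ge j/(2\Gamma)$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{t:framework}]
We first bound the cost of a node. By Hoeffding's inequality and
Lemma~\ref{l:filter}(i), each estimate is off by more than $1/16$ with
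probability at most $2e^{-m/128}\le m^{-3}$. Every iteration deletes
points with probability at least $1/2$. This is clear if a filter
reports a ball with probability more than $1/32$. Otherwise it follows
from Lemma~\ref{l:filter}(iii), since with probability at least $1/2$ at
most a quarter of the estimates are off. At most $O(m\log m)$ balls are
deleted, and Step~3 is executed $O(\log m)$ times. So the expected
number of iterations is $O(m\log m)$. The node is built in expected time
$|P'|\poly(m)$, and a query spends $\poly(m)$ time in it.

Next we bound the cost of a tree. By Lemma~\ref{l:filter}(i) each child
has at most $|P'|/m$ points, so the depth is at most $\log_mn$. For
$L\ge m$, the interval $[L,2L)$ contains between $L/2$ and $2L$
integers. Hence a point of $G$ is placed in at most $2\E L(y)=2$
children in expectation, and the expected total size of all nodes is
$O(n2^{\log_mn})=O(n^{1+\eps})$. By Lemma~\ref{l:filter}(ii), the
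expected number of children of a node that a query enters is at most
\[
1+O(\log m)\sum_{j=m}^{2m^2}\frac{2\Gamma}{j}=O(\Gamma\log^2m)\le m^{517\eps}.
\]
So the query visits $O(n^{517\eps})$ nodes in expectation.

Finally, let $y\in P'$ be within distance $r$ of $q$. If $y$ is deleted
with a ball, the query succeeds at this node. If $y$ goes to the default
child, the query follows it. Otherwise $y$ is deleted with a set $G$.
The probability that any estimate for $y$ at this node is off by more
than $1/16$ is $O(m\log m)m^{-3}\le1/6$, and if none is, then
$p_y\ge3/4$. In that case, by Lemma~\ref{l:filter}(iv), the event
\[
\mathcal E=\{L(y)\ge m\text{ and }\hat L(q)\ge L(y)/\Gamma\}
\]
has $\Pr_y[\mathcal E]\ge1/2$. Let $\mathcal E_j$ be the event that the
$j$th fresh filter satisfies $\mathcal E$ and $L_j(y)\le j<2L_j(y)$. On
this event, its child contains $y$ and is entered by $q$. The events
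$\mathcal E_j$ are independent, and
\[
\sum_j\Pr[\mathcal E_j]\ge\E\left[\tfrac12L(y)1_{\mathcal E}\right]
=\tfrac12{\Pr}_y[\mathcal E]\ge\tfrac14 .
\]
So one of them occurs with probability at least $1-e^{-1/4}>1/5$.

Altogether, with probability at least $1/6$ the query either succeeds or
enters a child that contains $y$. A tree therefore succeeds with
probability at least $6^{-1-\log_mn}\ge n^{-\eps}/6$, and $O(n^\eps)$
trees suffice.
\end{proof}

\section{Channels from linear programs}\label{s:lp}

In this section $X$ is a normed space with an LP of size $M$. We
construct the procedure required by Theorem~\ref{t:framework}.

\subsection{Normalization}

Call a finitely supported distribution $\nu$ on the unit ball of $X$
{\em normalized} if $x\sim\nu$ satisfies $\E x=0$ and $\E\|x\|\ge1/32$.

\begin{lemma}\label{l:normalize}
Given $R>0$ and $\mu$ with finite support $Y$, in expected time
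$|Y|\poly(M)$ we can find either a dense ball of radius $R$, or a
$(1/R)$-Lipschitz map $\phi$ from $X$ to its unit ball that takes $\mu$
to a normalized distribution. The map can be stored and evaluated at
cost $\poly(M)$.
\end{lemma}
\begin{proof}
For $y\in Y$, let $R(y)$ be the least radius with $\mu(B(y,R(y)))>1/2$.
Draw $y_0\sim\mu$ and set $R_0=R(y_0)$. If $R_0\le R$, we have a dense
ball. Otherwise let $\pi$ be the radial retraction onto $B(y_0,2R_0)$,
which is $2$-Lipschitz in every norm, and define
\[
\phi(x)=\frac{\pi(x)-\E_{y\sim\mu}\pi(y)}{4R_0}.
\]
We return $\phi$ if $\E\|\phi(y)\|\ge1/32$, and start again if not.

Let $R^*=R(y^*)$ be the minimum of $R(y)$. With probability more than
$1/2$ we have $y_0\in B(y^*,R^*)$, and so $R_0\le2R^*$. It suffices to
show that in this case $S=\{y\in Y:\|\phi(y)\|<1/16\}$ has mass at most
$1/2$. This is clear if $S$ is disjoint from $B(y_0,R_0)$, so suppose
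that $y_1$ lies in both. The diameter of $\pi(S)$ is less than $R_0/2$.
Hence $\pi(S)$ lies in the interior of $B(y_0,2R_0)$, which means that
$\pi$ fixes every point of $S$. Thus $S$ lies in a ball around $y_1$ of
radius less than $R_0/2\le R^*$, and such a ball has mass at most $1/2$.
\end{proof}

A channel of radius $\delta=r/R$ for the normalized distribution,
defined for queries in the unit ball, can be composed with $\phi$ to
give a channel of radius $r$ for $\mu$. So if we can construct
$(\eps,m)$-channels of radius $\delta$ for all normalized distributions,
Theorem~\ref{t:framework} gives approximation $1+1/\delta$.

\subsection{Smoothing the primal and the dual}\label{s:smooth}

Let $\nu$ be normalized, and let $x\sim\nu$. A {\em start} is a choice
of $a^0_x\in\Ac$ and $g^0_x\in\Bc$ for each $x\in\supp(\nu)$ such that
\[
\E\|x-Aa^0_x\|\le\eta\qquad\text{and}\qquad\ip{g^0_x}{x}=\|x\|.
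\]
For example, exact primal and dual solutions form a start, after the
dummy variable is used to raise the primal cost to $1$. Let
$\bar a=\E a^0_x$ and $\bar b=\E b(g^0_x)$. Since $\E x=0$, we have
$\|A\bar a\|\le\eta$, and Equation~\eqref{e:slack} gives
\begin{equation}\label{e:means}
\ip{\bar a}{\bar b}\ge1-\eta .
\end{equation}

For a non-negative $f\in\R^M$ with $\|f\|_1\le2$, define a distribution
$[f]$ on $\{0,\ldots,M\}$ by
\[
[f]_i=\frac{f_i}{4}+\frac1{2M+2},\qquad\text{where }f_0=2-\|f\|_1 .
\]
We treat the two sides of the LP in the same way. Each {\em side} has a
polytope $\Cc$, a non-negative loss that is convex on $\Cc$, and an
affine map $p$ from $\Cc$ to distributions:
\[
\begin{array}{llll}
\text{primal:}&\Cc=\Ac,&\loss(x,a)=\|x-Aa\|,&p(a)=[(a_i\bar b_i)_i];\\[3pt]
\text{dual:}&\Cc=\Bc,&\loss(x,g)=\|x\|-\ip{g}{x},&p(g)=[(\bar a_ib_i(g))_i].
\end{array}
\]
The maps $p$ are well defined by Equation~\eqref{e:slack}. Both
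$x\mapsto p(a^0_x)$ and $x\mapsto p(g^0_x)$ have mean
$\sigma=[(\bar a_i\bar b_i)_i]$. The {\em height} $H$ of the start is
$2$ plus the larger of their informations. We always have
$H\le2+\ln(M+1)$.

\begin{lemma}\label{l:main}
Given a normalized $\nu$ and a start of height $H$, in time
$|\supp(\nu)|\poly(M)$ we can construct an $(\eps,O(M))$-channel for
$\nu$ of radius $\Omega(\eps/\log H)$.
\end{lemma}

For either side and $0<t\le1$, consider the following program. Its
variables are points $u_x\in\Cc$ for $x\in\supp(\nu)$, and we write
$w_x=p(u_x)$:
\begin{equation}\label{e:program}
V(t)=\min_u\Big\{\E\loss(x,u_x)+t\,I(w)+\KL{\bar w}{\sigma}\Big\}.
\end{equation}
By Equation~\eqref{e:info}, the objective equals
\begin{equation}\label{e:convex}
\E\big[\loss(x,u_x)+t\KL{w_x}{\sigma}\big]+(1-t)\KL{\bar w}{\sigma},
\end{equation}
so the program is convex. We need two facts about it.

\begin{claim}\label{c:gap}
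On at least one of the two sides, $V(1)>3\eta$.
\end{claim}
\begin{proof}
Suppose not. Let $a_x$ and $g_x$ be optimal at $t=1$ on the two sides,
and let $b_x=b(g_x)$. On each side, the expected loss and
$\E\KL{w_x}{\sigma}$ are both at most $3\eta$. By the inequalities of
Pinsker and Jensen, $\E\|w_x-\sigma\|_1\le\sqrt{6\eta}$. Therefore
\[
\E\sum_i\bar b_i|a_{x,i}-\bar a_i|\le4\sqrt{6\eta}
\qquad\text{and}\qquad
\E\sum_i\bar a_i|b_{x,i}-\bar b_i|\le4\sqrt{6\eta}.
\]
Any non-negative numbers $\alpha,\bar\alpha,\beta,\bar\beta$ satisfy
\[
\alpha\beta\ge\min(\alpha,\bar\alpha)\min(\beta,\bar\beta)
\ge\bar\alpha\bar\beta-\bar\beta|\alpha-\bar\alpha|-\bar\alpha|\beta-\bar\beta| .
\]
Summing this over the coordinates and using Equation~\eqref{e:means},
\[
\E\ip{a_x}{b_x}\ge1-\eta-8\sqrt{6\eta}>0.98 .
\]
On the other hand,
$\ip{g_x}{Aa_x}\ge\|x\|-\loss(x,g_x)-\loss(x,a_x)$. So
Equation~\eqref{e:slack} gives $\E\ip{a_x}{b_x}\le1-1/32+6\eta<0.97$, a
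contradiction.
\end{proof}

\begin{claim}\label{c:stable}
On either side, let $w$ come from an optimal solution
of~\eqref{e:program}. Then $w$ extends to all of $X$ in such a way that
$t\KL{w_x}{w_{x'}}\le2\|x-x'\|$ for all $x,x'\in X$.
\end{claim}
\begin{proof}
Let $\zeta_i=\ln(\bar w_i/\sigma_i)$. For $x\in X$ and $u\in\Cc$, define
\begin{equation}\label{e:F}
F_x(u)=\loss(x,u)+t\KL{p(u)}{\sigma}+(1-t)\ip{\zeta}{p(u)} .
\end{equation}
A minimizer of~\eqref{e:convex} remains a minimizer when the last term,
which is differentiable, is replaced by its linearization at that
minimizer. The resulting objective is $\E F_x(u_x)$ plus a constant. So
$u_x$ minimizes $F_x$ for each $x\in\supp(\nu)$. For all other $x$, we
define $u_x$ to be a minimizer of $F_x$, and set $w_x=p(u_x)$.

The difference $\KL{p}{\sigma}-\KL{p}{w_x}$ is linear in $p$. Hence
$F_x(u)-t\KL{p(u)}{w_x}$ is convex in $u$. At $u_x$ it has the same
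value and the same directional derivatives as $F_x$, so it is also
minimized there. That is,
\begin{equation}\label{e:threepoint}
F_x(u)\ge F_x(u_x)+t\KL{p(u)}{w_x}\qquad\text{for all }u\in\Cc .
\end{equation}
Apply this to $x$ with $u=u_{x'}$, and to $x'$ with $u=u_x$. Adding the
two inequalities gives
\[
t\KL{w_x}{w_{x'}}+t\KL{w_{x'}}{w_x}\le\psi(x)-\psi(x'),
\quad\text{where }\psi(\cdot)=\loss(\cdot,u_{x'})-\loss(\cdot,u_x).
\]
On the primal side $\psi$ is a difference of two $1$-Lipschitz
functions. On the dual side $\psi=\ip{u_x-u_{x'}}{\cdot}$. In both cases
it is $2$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:main}]
Take the side given by Claim~\ref{c:gap}, and let
$J=\lceil\log_2(H/\eta)\rceil$. Substituting the start
into~\eqref{e:program} gives $V(2^{-J})\le\eta+2^{-J}H\le2\eta$. Let
$I_t$ be the information of an optimal solution for $t$. Substituting
that solution into the program for $2t$ gives $V(2t)\le V(t)+tI_t$.
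Hence
\[
\sum_{t\in\{2^{-J},\ldots,1/4,1/2\}}tI_t\ \ge\ V(1)-V(2^{-J})\ >\ \eta ,
\]
and one of these $J$ values of $t$ has $tI_t\ge\eta/J$.

Let $w$ be the solution for this $t$, and let $\hat w$ be its extension
from Claim~\ref{c:stable}. Set $\delta=\eps\eta/(6J)$. If
$\|x-q\|\le\delta$, then
\[
\KL{w_x}{\hat w_q}\le\frac{2\delta}{t}\le\frac{2\delta J}{\eta}I_t=\frac\eps3I(w),
\]
which gives Property~\ref{p:stable}. All entries are at least
$1/(2M+2)$ and $I(w)\ge\eta/J$, which gives Property~\ref{p:nondeg} with
$m=O(M)$. To evaluate $\hat w_q$ we minimize $F_q$, and for this we only
need to store $\bar a$, $\bar b$, $\zeta$, $t$ and the side. This gives
Property~\ref{p:short}. Appendix~\ref{app:numerics} verifies the running
time, and shows that approximate minimizers suffice.
\end{proof}

\subsection{Application to EMD}

We apply Lemma~\ref{l:main} to exact solutions, for which
$H=O(\log M)$. Lemma~\ref{l:normalize} and Theorem~\ref{t:framework},
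with $\eps=\Theta(\rho)$, now give the first two rows of
Figure~\ref{f:results}:

\begin{theorem}\label{t:lp}
Every norm with an LP of size $M$ has a near neighbor scheme with
approximation $O(\frac1\rho\log\log M)$, exponent $\rho$ and overhead
$\poly(M)$. In particular, EMD over any $N$-point metric has a scheme
with approximation $O(\frac1\rho\log\log N)$, exponent $\rho$ and
overhead $\poly(N)$.
\end{theorem}

\section{Pyramid transform of flows}\label{s:planar}

In this section we remove one more logarithm in the plane. We show that
every normalized distribution has either a start of height
$O(\log\log\Delta)$, or a channel of constant radius.

Embed $[\Delta]^2$ isometrically in the discrete torus $\mathbb Z_N^2$,
where $N=2^l$ and $2\Delta\le N<4\Delta$. Orient its edges to the right
and upward. For a function $f$ on the vertices, $\nabla f$ is its vector
of differences along the edges, and $\partial=\nabla^T$. The EMD norm of
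a vector with coordinate sum zero is
\[
\|x\|=\min\{\|v\|_1:\partial v=x\}=\max\{\ip{f}{x}:\|\nabla f\|_\infty\le1\}.
\]
We use the LP whose variables are the positive and negative parts of $v$
and the dummy, all with cost $1$. Then $M=4N^2+1$, the polytope $\Ac$ is
the probability simplex, and $b_i(g)\le2$ for all $g\in\Bc$ and all $i$.

We say that an edge belongs to a set $Q$ of vertices if its tail does.
We write $v1_Q$ for the restriction of $v$ to these edges, and
$|v|(Q)=\|v1_Q\|_1$. For each $x$ in the unit ball fix an optimal flow
$v_x$, so that $\|v_x\|_1\le1$. Let $\nu$ be normalized, let $x\sim\nu$,
and put $\bar v(Q)=\E|v_x|(Q)$. We use the parameters
\[
\xi=\frac{\eta}{64l},\qquad h_j=\lfloor\xi2^j\rfloor,\qquad
K=(20l)^{32/(\eps\eta)} .
\]

Impose nested grids on the torus, with {\em cells} of side $2^j$ at
level $j=0,\ldots,l$. The cell at level $l$ is the root, and $Q^+$
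denotes the parent of $Q$. For a non-root cell $Q$, let $d_Q(z)$ be the
distance from $z\in Q$ to the outermost ring of vertices of $Q$, and let
$d_Q=0$ outside $Q$. Call a vertex $z$ {\em marginal} if, at some level
$j<l$ with $h_j\ge1$, its cell $Q$ has $d_Q(z)\le h_j$. If all grids are
shifted by the same uniformly random vector, this happens at level $j$
with probability at most $4(h_j+1)/2^j\le8\xi$. By trying all shifts, we
can therefore ensure that
\begin{equation}\label{e:marginal}
\bar v(\text{marginal vertices})\le8\xi l=\eta/8 .
\end{equation}

\subsection{Blurring the heavy cells}

For $x\in\supp(\nu)$, call a cell $Q$ {\em heavy} if
$|v_x|(Q)>K\bar v(Q)$. Let $\Sc_x$ be the set of maximal heavy cells;
these are disjoint. The root is not heavy, since its $\bar v$-mass is
$\E\|x\|\ge1/32$. So every $Q\in\Sc_x$ has a parent that is not heavy,
and
\begin{equation}\label{e:stop}
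K\bar v(Q)<|v_x|(Q)\le K\bar v(Q^+).
\end{equation}
For a cell $Q$ at level $j$, let $T_Q$ be the operator that averages the
translates of a function, or of a flow, by all vectors in
$\{-h_j,\ldots,h_j\}^2$. It is self-adjoint and commutes with $\nabla$.
Define the {\em blurred flow}
\[
\tilde v_x=v_x-\sum_{Q\in\Sc_x}v_x1_Q+\sum_{Q\in\Sc_x}T_Q(v_x1_Q).
\]
Note that $\|\tilde v_x\|_1\le\|v_x\|_1\le1$.

\begin{lemma}\label{l:blur}
If $\E\|x-\partial\tilde v_x\|\le\eta$, then the blurred flows and exact
dual solutions form a start of height $O(\log K)$.
\end{lemma}
\begin{proof}
Let $a^0_x$ consist of the positive and negative parts of $\tilde v_x$,
with $1-\|\tilde v_x\|_1$ on the dummy. Only the height needs proof. We
first find a vector $\omega$, independent of $x$, that bounds
$|\tilde v_x|$ on every edge.

If a vertex $z$ is in no heavy cell, then $|v_x|\le K\bar v(\{z\})$ on
its two edges. These bounds sum to at most $2K$ over all $z$. If
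$Q\in\Sc_x$ is at level $j$, then $T_Q(v_x1_Q)$ is supported on the at
most $18\cdot4^j$ edges of $Q$ and its eight neighboring cells. By
Equation~\eqref{e:stop} and $2h_j+1\ge\xi2^j$, its entries have
magnitude at most $K\bar v(Q^+)/(\xi^24^j)$. Let $\omega$ be the sum of
these bounds over all vertices and all non-root cells. Since
$\sum_Q\bar v(Q^+)\le4l$,
\[
\|\omega\|_1\le2K+72Kl/\xi^2=K^{O(1)} .
\]
As $\bar b_i\le2$, the distributions $p(a^0_x)$ are all bounded by one
vector of total mass $\|\omega\|_1+O(1)$. As $b_i(g)\le2$ and
$\|\bar a\|_1=1$, the distributions $p(g^0_x)$ are all bounded by one
vector of total mass $O(1)$. Now apply Equation~\eqref{e:dom}.
\end{proof}

\subsection{A channel on the cells}

If blurring changes $x$ substantially, then the flow in the heavy cells
is forced by the structure of $x$ inside those cells. Every vector close
to $x$ must then send flow through the same cells.

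\begin{lemma}\label{l:witness}
If $\E\|x-\partial\tilde v_x\|>\eta$, then we can compute numbers
$0\le\theta_x(Q)\le|v_x|(Q)$, for $Q\in\Sc_x$, such that
$\E\sum_Q\theta_x(Q)\ge\eta/4$ and, for every $q$ in the unit ball,
\begin{equation}\label{e:robust}
\sum_{Q\in\Sc_x}\max\{\theta_x(Q)-|v_q|(Q),\,0\}\le\|x-q\| .
\end{equation}
\end{lemma}
\begin{proof}
Fix $x$, and let $f$ be a $1$-Lipschitz function with
$\ip{f}{x-\partial\tilde v_x}=\|x-\partial\tilde v_x\|$. For
$Q\in\Sc_x$ at level $j$, let $g_Q=(f-T_Qf)/2$. This function is
$1$-Lipschitz and satisfies $|g_Q|\le h_j$. Moreover,
\[
\|x-\partial\tilde v_x\|=\ip{\nabla f}{v_x-\tilde v_x}
=2\sum_{Q\in\Sc_x}\ip{\nabla g_Q}{v_x1_Q}.
\]
Define $f_Q=\max(-d_Q,\min(d_Q,g_Q))$ and $\theta_x(Q)=|\ip{f_Q}{x}|$.
The function $f_Q$ is $1$-Lipschitz, and its gradient is supported on
the edges of $Q$. So for every $q$ in the unit ball, including $q=x$,
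\begin{equation}\label{e:local}
|\ip{f_Q}{q}|=|\ip{\nabla f_Q}{v_q1_Q}|\le|v_q|(Q).
\end{equation}
On an edge of $Q$ whose tail is not marginal we have
$\nabla f_Q=\nabla g_Q$. (If $h_j=0$, both functions are zero.) On the
other edges they differ by at most $2$. Hence
\[
\|x-\partial\tilde v_x\|\le2\sum_Q\theta_x(Q)+4|v_x|(\text{marginal vertices}).
\]
Taking expectations and using Equation~\eqref{e:marginal} gives
$\E\sum_Q\theta_x(Q)\ge\eta/4$.

The gradients of the $f_Q$ have disjoint supports, so $\sum_Q\pm f_Q$ is
$1$-Lipschitz for every choice of signs. Thus
$\sum_Q|\ip{f_Q}{x-q}|\le\|x-q\|$. Together with
Equation~\eqref{e:local}, this gives Equation~\eqref{e:robust}.
\end{proof}

\begin{lemma}\label{l:cells}
If $\E\|x-\partial\tilde v_x\|>\eta$, then we can construct an
$(\eps,2KN^2)$-channel for $\nu$ of radius $\delta=\eps\eta/64$.
\end{lemma}
\begin{proof}
The alphabet consists of the non-root cells and a symbol $\perp$, so its
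size is at most $2N^2$. Set $\theta_x(Q)=0$ for $Q\notin\Sc_x$, and let
\[
\hat\theta_q(Q)=\frac{|v_q|(Q)+\bar v(Q^+)}{10l}.
\]
The sums of $\theta_x$ and $\hat\theta_q$ over the cells are at most $1$
and $1/2$, respectively. Make both into distributions by putting the
remaining mass on $\perp$. To get $w_x$ and $\hat w_q$, mix each with
the uniform distribution, giving the latter weight $1/K$. All entries
are then at least $1/(2KN^2)$, and Property~\ref{p:short} is clear.

To bound the information, consider the event that the symbol lies in
$\Sc_x$. If the symbol is drawn from $w_x$, this event has probability
$\alpha\ge\eta/8$. Suppose instead that it is drawn from $\bar w$,
independently of $x$. We have $\E\theta_x(Q)\le\bar v(Q)$ for each cell,
and $\sum_{Q\in\Sc_x}\bar v(Q)\le1/K$ by Equation~\eqref{e:stop}. So the
event now has probability $\beta\le2/K$. By the data processing
inequality and the choice of $K$,
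\[
I(w)\ge\alpha\ln(1/\beta)-\ln2\ge\frac{\eta}{16}\ln K\ge1 .
\]

Now let $\|x-q\|\le\delta$. Call $Q\in\Sc_x$ {\em missed} if
$|v_q|(Q)<\theta_x(Q)/2$. By Equation~\eqref{e:robust}, the missed cells
have total $\theta_x$-mass at most $2\delta$. The ratio
$\theta_x/\hat\theta_q$ is at most $10Kl$ on these cells, by
Equation~\eqref{e:stop}. It is at most $20l$ on the other cells of
$\Sc_x$, and at most $2$ on $\perp$. Mixing does not increase relative
entropy, so
\[
\KL{w_x}{\hat w_q}\le\ln(20l)+2\delta\ln K=\frac{\eps\eta}{16}\ln K\le\eps I(w).
\qedhere
\]
\end{proof}

Both cases take time $|\supp(\nu)|\poly(\Delta)$. We have
$\log K=O(\log\log\Delta)$, and in particular $K=O(\Delta)$. Hence
either Lemmas~\ref{l:blur} and~\ref{l:main}, or Lemma~\ref{l:cells},
yield an $(\eps,O(\Delta^3))$-channel of radius
$\Omega(1/\log\log\log\Delta)$. By Lemma~\ref{l:normalize} and
Theorem~\ref{t:framework}, we obtain the third row of
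Figure~\ref{f:results}:

\begin{theorem}\label{t:planar}
For every constant $\rho>0$, EMD over $[\Delta]^2$ has a near neighbor
scheme with approximation $O(\log\log\log\Delta)$, exponent $\rho$ and
overhead $\poly(\Delta)$.
\end{theorem}

\section{Beyond finite ground sets}\label{s:sparse}

We now let the data and the query be arbitrary distributions on $\R^d$,
each supported on at most $s$ points. The data may use $ns$ different
ground points, so Theorem~\ref{t:lp} cannot be applied directly.

\begin{theorem}\label{t:sparse}
For every constant $\rho>0$, EMD between distributions supported on at
most $s$ points of $\ell_1^d$ or $\ell_2^d$ has a near neighbor scheme
with approximation $O(\log\log s)$, exponent $\rho$ and overhead
$\poly(s,d)$.
\end{theorem}

A random linear map embeds $\ell_2^d$ into $\ell_1^{O(d)}$ with constant
distortion, with high probability~\cite{FLM77}. So we only consider
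$\ell_1^d$. We will show that each data point either can be moved onto a
small sampled ground set, or can be hashed well.

\subsection{Hashing away from a sample}

Let $T=\max(s,\lceil32^{1/\eps}\rceil)$, $C_0=48/\eps$, and
$k=\lceil\ln(2sT)\rceil\le3\ln T$. Given a data set $P'$, let $U$ be the
union of the supports of $2sT$ independent uniform samples from $P'$.
For a distribution $x$, define
\[
W(x)=\sum_ux(u)\dist(u,U).
\]
This is the cost of {\em rounding} $x$, i.e., of moving each of its
points to the nearest point of $U$. Note that
$|W(x)-W(x')|\le\emd(x,x')$.

Choose independent uniform shifts $z_1,\ldots,z_k\in[0,1)^d$. The
{\em label} of $u\in\R^d$ at scale $\tau$ is
$(\tau,\lfloor u/\tau+z_1\rfloor,\ldots,\lfloor u/\tau+z_k\rfloor)$. Two
points at distance $\lambda\tau$ have the same label at scale $\tau$
with probability at most $e^{-k\lambda}$ and, if $\lambda\le1$, at least
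$(1-\lambda)^k$.

If $W(x)>0$, define a distribution $\pi_x$ on labels as follows. Pick
$u$ with probability $x(u)\dist(u,U)/W(x)$. Pick $\tau$ uniformly from
the two powers of two in $(\dist(u,U)/4,\dist(u,U)]$. Output the label
of $u$ at scale $\tau$.

The hash value $h(x)$ is a correlated sample from $\pi_x$, in the sense
of~\cite{KT02,Cha02}. Each label $i$ gets an independent exponential
variable $e_i$ of mean $1$, and $h(x)$ is the label that minimizes
$e_i/\pi_x(i)$. We store $e_i$ for the labels used by the data, and a
query draws any others that it needs. Given the shifts, $h(x)$ has law
$\pi_x$. For a label $i$ in the support of both $\pi_x$ and $\pi_{x'}$,
\begin{equation}\label{e:race}
\Pr[h(x)=h(x')=i]
=\Big(\sum_j\max\Big\{\frac{\pi_x(j)}{\pi_x(i)},\frac{\pi_{x'}(j)}{\pi_{x'}(i)}\Big\}\Big)^{-1}
\ge\frac12\min\{\pi_x(i),\pi_{x'}(i)\}.
\end{equation}
If $W(x)=0$, then $x$ has no hash value and collides with nothing.

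\begin{lemma}\label{l:far}
For every query $q$, the expected number of $y\in P'$ with $h(y)=h(q)$
is at most $|P'|/T$.
\end{lemma}
\begin{proof}
Let $y$ be uniform in $P'$. For a fixed $v\in\supp(q)$, the event
$\dist(v,\supp(y))<\dist(v,U)$ has probability at most $1/(2sT+1)$, by
symmetry between $y$ and the samples. So with probability at least
$1-1/(2T)$ it holds for no $v\in\supp(q)$. Fix such $y$ and $U$. The
value $h(q)$ is distributed as the label of a pair $(v,\tau)$ that is
independent of the shifts. Every point of $\supp(y)$ is at distance at
least $\dist(v,U)\ge\tau$ from $v$. So one of them shares this label
with probability at most $se^{-k}\le1/(2T)$.
\end{proof}

\begin{lemma}\label{l:near}
Fix $U$. If $W(y)>C_0r$ and $\emd(y,q)\le r$, then
$\Pr[h(y)=h(q)]\ge T^{-2\eps}$.
\end{lemma}
\begin{proof}
We have $0<W(q)\le2W(y)$. Let $\gamma$ be an optimal coupling of $y$ and
$q$, and call a pair $(u,v)$ {\em short} if
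$\|u-v\|_1<2\dist(u,U)/C_0$. The other pairs contribute at most $C_0r/2$
to the sum $W(y)=\sum\gamma(u,v)\dist(u,U)$. So the short pairs
contribute at least $W(y)/2$.

For a short pair, $\dist(u,U)$ and $\dist(v,U)$ are within a factor of
$2$. Hence $u$ and $v$ have a common scale $\tau$, and
$\|u-v\|_1\le8\tau/C_0$. They get the same label at this scale with
probability at least $(1-8/C_0)^k\ge e^{-16k/C_0}\ge T^{-\eps}$. If they
do, the pair contributes at least
\[
\gamma(u,v)\min\Big\{\frac{\dist(u,U)}{2W(y)},\frac{\dist(v,U)}{2W(q)}\Big\}
\ge\frac{\gamma(u,v)\dist(u,U)}{8W(y)}
\]
to the mass of that label under both $\pi_y$ and $\pi_q$. Therefore
$\E\sum_i\min\{\pi_y(i),\pi_q(i)\}\ge T^{-\eps}/16$. By
Equation~\eqref{e:race}, the collision probability is at least
$T^{-\eps}/32\ge T^{-2\eps}$.
\end{proof}

\subsection{Reduction to a finite ground set}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
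We build a tree of depth $\lceil\log_Tn\rceil$. At an internal node with
data set $P'$, choose fresh $U$ and $h$. Round the points with
$W(y)\le C_0r$, and store them in the scheme of Theorem~\ref{t:lp} for
EMD over $U$, with radius $(2C_0+2)r$ and exponent $\eps$. Since
$|U|=O(s^3)$, that scheme has approximation $C_1=O(\log\log s)$ and
overhead $\poly(s)$. Distribute the other points among the children
according to $h$.

At an internal node, a query $q$ with $W(q)\le(C_0+1)r$ is rounded and
submitted to the scheme stored there. By the triangle inequality, any
answer comes from a data point within $(C_1+1)(2C_0+2)r$ of $q$. If
there is no answer, or if $W(q)$ is larger, the query moves to the child
$h(q)$, provided it exists. At a leaf, it looks for a point within
distance $r$ by a linear scan. By Lemma~\ref{l:far}, it scans at most
one point in expectation. So one tree has query time $n^\eps\poly(s,d)$,
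and space and preprocessing time $n^{1+\eps}\poly(s,d)$, up to a factor
$O(\log n)$.

Suppose that the current node contains a point $y$ with
$\emd(y,q)\le r$. If $W(y)\le C_0r$, then $W(q)\le(C_0+1)r$ and the
roundings of $y$ and $q$ are within $(2C_0+2)r$ of each other. So the
query is answered with probability at least $2/3$. Otherwise, by
Lemma~\ref{l:near}, $q$ and $y$ hash to the same child with probability
at least $T^{-2\eps}$. A tree therefore succeeds with probability at
least $\frac23(nT)^{-2\eps}$. We use $O((nT)^{2\eps})$ independent trees
and take $\eps=\rho/4$.
\end{proof}

\appendix

\section{Approximate minimization}\label{app:numerics}

Here we complete the algorithmic part of Lemma~\ref{l:main}. We use two
standard facts. A linear program can be solved exactly with a number of
operations polynomial in the encoding length of its constraint matrix,
whatever the right-hand side~\cite{Tar86}. The ellipsoid method
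minimizes a convex function over a rational polytope to within additive
error $\kappa$, using a number of approximate evaluations that is
polynomial in the encoding length and $\log(1/\kappa)$~\cite{GLS88}. The
cube used to truncate $\Ac$ and $\Bc$ need only contain a preimage of
each vertex of the unit ball and a point of each minimal face of $\Bc$.
So it has polynomial encoding length.

Fix a side and $t\in\{2^{-J},\ldots,1/2\}$; note that $1/t=O(M)$. Write
$F^\zeta_x$ for the function in Equation~\eqref{e:F} with an arbitrary
vector $\zeta$. Let $w$ be the exact solution, and let
$\zeta^*_i=\ln(\bar w_i/\sigma_i)$. Define
\[
\Phi(\zeta)=\E\min_{u\in\Cc}F^\zeta_x(u)-(1-t)\sum_i\sigma_ie^{\zeta_i}.
\]
The first term is concave, and $(1-t)\bar w$ is a supergradient of it at
$\zeta^*$. Hence $\zeta^*$ maximizes $\Phi$. It lies in the cube
$\|\zeta\|_\infty\le\ln(2M+2)$, on which the second term makes $\Phi$
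strongly concave with modulus $\Omega(M^{-2})$. The function $\Phi$ has
$M+1$ variables, and evaluating it takes one minimization over $\Cc$ for
each $x\in\supp(\nu)$. So in time $|\supp(\nu)|\poly(M,\log(1/\kappa))$
we can find $\zeta$ with $\|\zeta-\zeta^*\|_\infty\le\kappa$.

For $x$ in the unit ball, let $u'_x\in\Cc$ minimize $F^\zeta_x$ to
within $\kappa$, as computed by a fixed deterministic algorithm, and let
$w'_x=p(u'_x)$. Then $u'_x$ minimizes $F^{\zeta^*}_x$ to within
$3\kappa$. By Equation~\eqref{e:threepoint} and Pinsker's inequality,
\[
\|w'_x-w_x\|_1\le\sqrt{6\kappa/t}.
\]
All these distributions have entries at least $1/(2M+2)$. So replacing
$w$ by $w'$ changes the information, and each relative entropy, by
$O(M\sqrt{\kappa/t})$.

We do this for both sides and all $J$ values of $t$, and keep the choice
that maximizes $tI(w')$. For a small enough $\kappa=(\eps/M)^{O(1)}$,
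the proof of Lemma~\ref{l:main} gives $tI(w')\ge\eta/(2J)$, and
Claim~\ref{c:stable} gives $t\KL{w'_x}{w'_q}\le3\delta$ whenever
$\|x-q\|\le\delta$. Since $\delta=\eps\eta/(6J)$, it follows that
$\KL{w'_x}{w'_q}\le\eps I(w')$. Thus the computed map $w'$, used for
both data points and queries, satisfies Properties~\ref{p:nondeg},
\ref{p:stable} and~\ref{p:short}.

\end{document}
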